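\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=25mm]{geometry}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{ex}[dfn]{Example}
\newtheorem*{rem}{Remark}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\EH}{\mathcal E^H}
\newcommand{\sB}{\mathsf B}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\slogan}[1]{\begin{center}\setlength{\fboxsep}{8pt}%
\fbox{\begin{minipage}{0.88\linewidth}\centering\bfseries #1\end{minipage}}\end{center}}

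\title{Stochastic Holonomy of One-Forms on RCD Spaces\\[1ex]
\Large The Hodge Theorem and Spectral Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that closed one-forms on an $\RCD(K,N)$ space are locally exact. Hence the harmonic one-forms of a compact $\RCD(K,N)$ space represent its first real cohomology. We then show that the spectrum and the heat flow of the Hodge Laplacian on one-forms are continuous under noncollapsed Gromov--Hausdorff convergence, with only a lower bound on Ricci curvature. The first positive eigenvalue on one-forms of a closed Riemannian manifold is bounded below in terms of the dimension and bounds for the Ricci curvature, diameter and volume. The main step is to prove that the integral of a closed form along a Brownian bridge has an atom.
\end{abstract}

\chapter*{Introduction}
Our purpose is to show that, under a lower Ricci curvature bound alone, the heat flow on one-forms detects the topology of a space and depends continuously on its metric.

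\section*{What should the heat flow on one-forms remember?}
Misumi \cite{Mis} attaches a stochastic transport to each energy whose semigroup is dominated by the scalar one. His transport represents the heat flow on one-forms, and the intended application is to RCD spaces. On a closed manifold, two facts give these objects their geometric meaning. A transport without curvature depends only on the homotopy class of the path, and the stationary states of the flow are the cohomology classes. Both come from the Poincar\'e lemma.

On RCD spaces, Gigli \cite{Gig} constructed the exterior derivative, the Hodge Laplacian and a de Rham group $H^1_{\mathrm{dR}}$ isomorphic to the space of harmonic one-forms. To our knowledge, it has remained open whether this group is topological; compare \cite{GR,MMP}. Theorems~\ref{thm:poincare} and~\ref{thm:hodge} answer this, with no noncollapsing assumption.
\slogan{Closed one-forms on an $\RCD(K,N)$ space $X$ are locally exact.\\
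If $X$ is compact, then $H^1_{\mathrm{dR}}(X)\cong H^1(X;\R)$.}

\section*{Is the flow stable?}
The spectrum on functions is continuous under lower Ricci bounds \cite{CC,GMS}. For one-forms, Honda \cite{Hon17} proved continuity along noncollapsed sequences of manifolds with \emph{two-sided} Ricci bounds. Theorem~\ref{thm:spectral} removes both the upper bound and the smoothness.
\slogan{Along a convergent noncollapsed sequence of compact $\RCD(K,n)$ spaces, the eigenvalues, eigenforms and heat flows on one-forms converge.}

Our last result is a statement about smooth manifolds (Corollary~\ref{cor:gap}).
\slogan{If $M^n$ is closed and connected, $\operatorname{Ric}\ge K$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$, then the first positive Hodge eigenvalue on one-forms is at least $c(n,K,D,v)>0$.}
Colbois and Courtois \cite{CoC} obtained such a bound under two-sided sectional curvature bounds. Honda and Mondino \cite{HM} obtained it for $n=4$ under two-sided Ricci bounds, and raised the general problem.

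\section*{How does stochastic transport help?}
The usual proof of the Poincar\'e lemma fills loops by surfaces. This is not available here: $d\alpha$ is defined only almost everywhere, and the space need not be a manifold. Bi-Lipschitz charts at regular points of noncollapsed spaces were recently obtained in \cite{OAI}. We do not use them, since we must also treat singular points and collapsed spaces.

Instead we study the integral $\sZ_t$ of $\alpha$ along Brownian motion $\sB$. If $\alpha$ were locally exact, $(\sB,\sZ)$ would be Brownian motion on a covering space. We recover the sheets of this covering in three steps.
\begin{enumerate}
\item If $d\alpha=0$, the process $(\sB,\sZ)$ satisfies the same gradient estimates as $\sB$. These estimates survive limits of spaces.
\item They bound the Fisher information that $(\sB_t,\sZ_t)$ carries about the starting point by about $n/2t$, where $n$ is the dimension. Near a regular point, $\sB_t$ alone nearly attains this bound. An induction on scales then shows that the law of $\sZ_1$ given $\sB_1$ has an atom.
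\item A Harnack-type estimate carries the atom to singular points. There, quantiles of the smoothed law converge to a primitive of $\alpha$.
\end{enumerate}
Since the first step is stable, the conclusion applies to limits of almost closed forms. This is what yields spectral convergence.

\section*{What is not proved here?}
All results concern degree one and $N<\infty$. The constant $c(n,K,D,v)$ comes from compactness and is not explicit. We do not describe the spectrum along collapsing sequences.

\chapter*{Prerequisites}
We use the scalar theory of RCD spaces \cite{AGS}, the calculus of \cite[Chapter~3]{Gig}, and stochastic integrals for Dirichlet forms \cite[Chapter~5]{FOT}. Sections~\ref{sec:flat} and~\ref{sec:atom} and Chapter~\ref{ch:conv} also use the convergence theory of \cite{GMS,AH}. The results we quote are listed as (S1)--(S7) below.

\chapter*{Basic setting}
Fix $K\le0$ and $N<\infty$. Throughout, $(X,\mathsf d,m)$ is an $\RCD(K,N)$ space with full support and more than one point. It is proper and geodesic. Multiplying the distance by a factor larger than one preserves the class. We write $P_t=e^{t\Delta}$, and $p_t$ for its kernel. The diffusion with generator $\Delta$ is $(\sB_t,\mathbb P_x)$; it is conservative. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $K$ and $N$.

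\begin{description}
\item[(S1) Scalar estimates \cite{AGS,Sav,JLZ,MN}.]
Balls of radius at most $20$ satisfy uniform doubling, Poincar\'e and Sobolev inequalities. A Sobolev function with $|df|\le1$ on an open set is locally $1$-Lipschitz there. The heat kernel is positive and locally Lipschitz. For $r\le1$, the product $m(B_r(x))\,p_{r^2}(x,y)$ is at most $C$, and it is at least $c$ when $\mathsf d(x,y)\le4r$. For $t\le1$,
\[
\|dP_tf\|_\infty\le C\min\{\|df\|_\infty,\ t^{-1/2}\|f\|_\infty\}.
\]
For each $o\in X$ there is $\varphi\colon X\to[0,1]$, equal to $1$ on $B_3(o)$ and supported in $B_4(o)$, with $|d\varphi|+|\Delta\varphi|\le C$. We fix $C_0=C_0(K,N)$ with $16|d\varphi|^2+|\Delta\varphi^2|+2|K|\le C_0$.

\item[(S2) Dimension \cite{MN,BS,GP}.]
There is an integer $n=\dim X\le N$ such that $L^2(T^*X)$ is isometric, as a module, to $L^2(X;\R^n)$, and the unique measured tangent cone at almost every point is $\R^n$. Call $x_0$ \emph{$(\eta,r_0)$-regular} if, for all $r\le r_0$, the space $(X,\mathsf d/r,m/m(B_r(x_0)),x_0)$ is $\eta$-close to normalized $\R^n$. Here we use a fixed metric for pointed measured Gromov--Hausdorff convergence. Given $\eta$, almost every point is $(\eta,r_0)$-regular for some $r_0>0$.

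\item[(S3) One-forms \cite{Gig}.]
A test function is a bounded Lipschitz $f\in\Dom(\Delta)$ with $\Delta f\in W^{1,2}$. A test form is a finite sum of forms $g\,df$ with $f,g$ test functions. The exterior derivative is closable on test forms, and $\delta$ is the adjoint of $d$. Put
\[
\EH(\omega)=\int(|d\omega|^2+|\delta\omega|^2)\,dm .
\]
Let $\cH_d$ and $\cH$ be the closures of the test forms for $\|\omega\|_2^2+\|d\omega\|_2^2$ and for $\|\omega\|_2^2+\EH(\omega)$. They are the spaces $H^{1,2}_d$ and $H^{1,2}_H$ of \cite{Gig}. Both are modules over the bounded Lipschitz functions, with the usual Leibniz rules. We have $dW^{1,2}\subset\cH_d$, $d\Dom(\Delta)\subset\cH$ and $d\circ d=0$. Each $\omega\in\cH$ has a covariant derivative, $d\omega(a,b)=\nabla\omega(a,b)-\nabla\omega(b,a)$, and
\begin{equation}\tag{W}\label{eq:W}
\EH(\omega)\ge\int(|\nabla\omega|^2+K|\omega|^2)\,dm .
\end{equation}
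For bounded $\omega,\theta\in\cH$, the function $\<\omega,\theta\>$ lies in $W^{1,2}$ and has differential $\nabla\omega(\cdot,\theta)+\nabla\theta(\cdot,\omega)$. The Hodge Laplacian $\Delta_H\ge0$ is the operator of $(\EH,\cH)$, and $\ker\Delta_H\cong H^1_{\mathrm{dR}}(X)$.

\item[(S4) Domination \cite{Bra}.]
We have $|e^{-t\Delta_H}\omega|\le e^{-Kt}P_t|\omega|$. Thus $\EH-K\|\cdot\|_2^2$ is a Kato form in the sense of \cite[Section~2.1]{Mis}. That is, if $\omega\in\cH$, $f\in W^{1,2}$ and $0\le f\le|\omega|$, then $|\omega|\in W^{1,2}$, $f\omega/|\omega|\in\cH$, and
\begin{equation}\tag{K}\label{eq:K}
\int\<d|\omega|,df\>\,dm\le\EH(\omega,f\omega/|\omega|)-K\int f|\omega|\,dm .
\end{equation}
If $X$ is compact, $\Delta_H$ has discrete spectrum $0\le\mu_1(X)\le\mu_2(X)\le\cdots$. For an $L^2$-normalized eigenform $\alpha$, domination and (S1) bound $\|\alpha\|_\infty+\|\delta\alpha\|_\infty$ in terms of $K$, $N$, the eigenvalue, the diameter and $m(X)$.

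\item[(S5) Convergence \cite{GMS,AH,AHT}.]
The notation $(X_j,o_j)\to(X,o)$ means pointed measured Gromov--Hausdorff convergence of $\RCD(K,N)$ spaces, realized in one proper ambient space. Functions and one-forms then have notions of weak and strong $L^2$ convergence. Bounded sequences have weakly convergent subsequences. Norms are weakly lower semicontinuous, also with continuous weights. Weak convergence with convergence of norms is strong convergence, and pairings of weakly with strongly convergent sequences converge.

A sequence $f_j$ bounded in $W^{1,2}$ subconverges strongly in $L^2_{\mathrm{loc}}$ to some $f\in W^{1,2}(X)$, with $df_j\to df$ weakly. Each $f\in W^{1,2}(X)$ is a limit of some $f_j$ with $f_j$ and $df_j$ strongly convergent. Heat kernels converge locally uniformly. If $w$ is a compactly supported Lipschitz function on the ambient space and $t>0$, we call $u_j=P^{X_j}_tw$ a \emph{test sequence}. It is uniformly bounded and Lipschitz, and $u_j$, $du_j$, $\Delta u_j$ converge strongly. So does $\<du_j,du_j'\>$ for two test sequences.

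\item[(S6) Noncollapsed spaces \cite{DPG}.]
An $\RCD(K,n)$ space is noncollapsed if $m$ is the $n$-dimensional Hausdorff measure; then $\dim X=n$. The pointed noncollapsed spaces with $m(B_1(o))\ge v>0$ form a compact class, on which the measure is Gromov--Hausdorff continuous. If $|K|r^2$ is small and $B_r(x)$ has almost Euclidean volume, then $B_{r/2}(x)$ is close to a Euclidean ball after rescaling.

\item[(S7) Topology.]
The space $X$ is semi-locally simply connected \cite{Wan}. So its first \v Cech and singular cohomology groups with real coefficients both equal $\operatorname{Hom}(\pi_1(X),\R)$. We write $b_1(X)$ for their dimension. If $X_j\to X$ and the diameters are bounded, then $\pi_1(X_j)$ surjects onto $\pi_1(X)$ for large $j$ \cite{SW}.
\end{description}

\chapter*{Notation}
\begin{tabular}{@{}p{0.2\textwidth}p{0.74\textwidth}@{}}
$\Lip_c$, $\fint$ & Compactly supported Lipschitz functions; the average with respect to $m$.\\
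$\sZ_t$ & The integral of $\alpha$ along $\sB$ up to time $t$.\\
$D_\lambda$, $P_t^\lambda$ & The connection $d+\ii\lambda\alpha$ and its heat semigroup.\\
$D$, $\cL$, $\cP_t$ & The gradient, generator and semigroup of $(\sB,\sZ)$ on $X\times\R$.\\
$F_z$ & The derivative of $F(x,z)$ in $z$. The operators $d,\delta,\nabla,\Delta$ act in $x$.\\
$\cS$ & Functions $F$ on $X\times\R$ such that every $\partial_z^kF$, $k\ge0$, is bounded and Lipschitz.
\end{tabular}

\chapter{Holonomy of a One-Form}
\section*{Overview}
A one-form defines a family of rank-one transports, which together make up a diffusion on $X\times\R$. We prove a Bochner inequality for this diffusion, with an error controlled by $d\alpha$. Limits of almost closed forms then satisfy a gradient estimate whose constants do not depend on the form (Theorem~\ref{thm:flat}).

\section*{Prior work}
Stochastic line integrals and the Feynman--Kac--It\^o formula for Dirichlet forms are treated in \cite{HRT,Hin}. A Bochner formula for magnetic Laplacians on manifolds appears in \cite{ELMP}. The interpolation below follows the Bakry--Ledoux method \cite{BGL}, and \eqref{eq:log} is an estimate of Souplet--Zhang type \cite{SZ}.

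\section{The transport defined by a one-form}
\begin{dfn}
A one-form $\alpha\in\Dom(\delta)$ is \emph{admissible} if it has bounded support and both $\alpha$ and $\delta\alpha$ are bounded.
\end{dfn}
Fix such a form. There is a continuous martingale additive functional $\mathsf M$ with quadratic variation $2\int|\alpha|^2(\sB)\,dt$, whose covariation with the martingale part of $f(\sB)$ is $2\int\<\alpha,df\>(\sB)\,dt$ \cite{FOT,HRT}. Put
\[
\sZ_t=\mathsf M_t-\int_0^t\delta\alpha(\sB_s)\,ds,\qquad
\cP_tF(x,z)=\E_x[F(\sB_t,z+\sZ_t)] .
\]
These are defined for $x$ outside a fixed null set. For $\lambda\in\R$ and complex $s\in W^{1,2}$, let $D_\lambda s=ds+\ii\lambda\alpha s$. The closed form $\|D_\lambda s\|_2^2$ has generator
\[
\Delta_\lambda s=\Delta s+2\ii\lambda\<\alpha,ds\>-\ii\lambda(\delta\alpha)s-\lambda^2|\alpha|^2s,\qquad \Dom(\Delta_\lambda)=\Dom(\Delta).
\]
Write $P_t^\lambda=e^{t\Delta_\lambda}$.

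\begin{lem}\label{lem:FKI}
We have $P_t^\lambda s(x)=\E_x[e^{\ii\lambda\sZ_t}s(\sB_t)]$ for a.e.\ $x$. For $s\in\Lip_c$ and $t\le1$,
\[
\|P_t^\lambda s\|_\infty+\|dP_t^\lambda s\|_\infty\le C'(\|s\|_\infty+\|ds\|_\infty),
\]
where $C'$ depends only on $K$, $N$, $\lambda$ and bounds for $\alpha$ and $\delta\alpha$.
\end{lem}
\begin{proof}
For $s\in\Dom(\Delta)$, It\^o's formula shows that $e^{\ii\lambda\sZ_t}s(\sB_t)$ has drift $e^{\ii\lambda\sZ_t}\Delta_\lambda s(\sB_t)$. So the generator of the semigroup defined by the expectation extends $\Delta_\lambda$, and the two semigroups agree. For the estimate, iterate
\[
P_t^\lambda s=P_ts+\int_0^tP_{t-r}(\Delta_\lambda-\Delta)P_r^\lambda s\,dr .
\]
The operator $\Delta_\lambda-\Delta$ is of first order with bounded coefficients. Since $(t-r)^{-1/2}$ is integrable, the series converges in $W^{1,2}$ and, by (S1), in the bounded Lipschitz norm.
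\end{proof}
Thus $e^{\ii\lambda\sZ_t}$ is the transport that \cite{Mis} associates with the Kato form $\|D_\lambda s\|_2^2$, acting from $\sB_t$ back to $\sB_0$.

A \emph{trigonometric polynomial} is a real function
\[
F(x,z)=a+\sum_{|k|\le l}s_k(x)e^{\ii k\lambda z},\qquad a\in\R,\quad\lambda>0 .
\]
Its coefficients $s_k$ lie in $\Lip_c$ unless we say otherwise. The operator $\cP_t$ replaces $s_k$ by $P_t^{k\lambda}s_k$. Hence it is symmetric on $X\times(\R/\frac{2\pi}\lambda\mathbb Z)$, with gradient and generator
\[
DF=dF+F_z\alpha,\qquad
\cL F=\Delta F+2\<\alpha,dF_z\>-(\delta\alpha)F_z+|\alpha|^2F_{zz}.
\]
In this chapter, $\iint$ denotes the integral over $X$ and one period in $z$.

\section{A Bochner inequality}
For a one-form $W$ on $X$ depending on $z$, set
\[
d^\alpha W=dW+\alpha\wedge W_z,\qquad
\delta^\alpha W=\delta W-\<\alpha,W_z\>,\qquad
\nabla^\alpha W=\nabla W+\alpha\otimes W_z .
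\]
Then $\delta^\alpha$ is the adjoint of $D$, and $\cL=-\delta^\alpha D$.

\begin{prp}\label{prp:bochner}
Let $\alpha\in\cH$ be admissible. Let $F$ be a trigonometric polynomial whose coefficients $s_k\in\Dom(\Delta)$ are bounded and Lipschitz, with $\Delta_{k\lambda}s_k\in W^{1,2}$. Put $\omega=DF$. For every nonnegative $g\in\cS$ with the same period,
\[
-\iint\Bigl(\tfrac12\<Dg,D|\omega|^2\>+g\<D\cL F,\omega\>\Bigr)
\ge\iint g\bigl(|\nabla^\alpha\omega|^2+K|\omega|^2\bigr)-\mathrm{Err}(g),
\]
where
\[
\mathrm{Err}(g)=\iint\bigl(gF_z^2|d\alpha|^2+F_z\,d\alpha(Dg,\omega)+g\,d\alpha(\omega,\omega_z)\bigr).
\]
\end{prp}
\begin{proof}\;
\begin{itemize}
\item We first twist \eqref{eq:W}. Let $z\mapsto W$ be periodic and $C^1$ with values in $\cH\cap L^\infty$. Expand
\[
\bigl(|d^\alpha W|^2+|\delta^\alpha W|^2-|\nabla^\alpha W|^2\bigr)-\bigl(|dW|^2+|\delta W|^2-|\nabla W|^2\bigr).
\]
The terms quadratic in $\alpha$ cancel. What remains is $-2\nabla W(W_z,\alpha)-2\,\delta W\<\alpha,W_z\>$. Integration by parts in $x$ turns this into
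\[
-2\,\partial_z[\nabla W(W,\alpha)]-2\nabla\alpha(W,W_z).
\]
The first term and the symmetric part of $\nabla\alpha$ contribute nothing to the integral in $z$. Therefore
\begin{equation}\label{eq:twistW}
\iint\bigl(|d^\alpha W|^2+|\delta^\alpha W|^2\bigr)\ge\iint\bigl(|\nabla^\alpha W|^2+K|W|^2-d\alpha(W,W_z)\bigr).
\end{equation}

\item We next localize. The assertion is linear in $g$, so we may add a small constant and assume $\inf g>0$. Put $\chi=\sqrt g$. By (S3), we may take $W=\chi\omega$ in \eqref{eq:twistW}. The Leibniz rules give
\begin{align*}
|d^\alpha W|^2+|\delta^\alpha W|^2&=g|d^\alpha\omega|^2+d^\alpha\omega(Dg,\omega)+\delta^\alpha\omega\;\delta^\alpha(g\omega)+|D\chi|^2|\omega|^2,\\
|\nabla^\alpha W|^2&=g|\nabla^\alpha\omega|^2+\tfrac12\<Dg,D|\omega|^2\>+|D\chi|^2|\omega|^2 .
\end{align*}
Now substitute $d^\alpha\omega=F_z\,d\alpha$, $\delta^\alpha\omega=-\cL F$ and $d\alpha(W,W_z)=g\,d\alpha(\omega,\omega_z)$, and integrate the term $\delta^\alpha\omega\;\delta^\alpha(g\omega)$ by parts.\qedhere
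\end{itemize}
\end{proof}

\section{Flat one-forms}\label{sec:flat}
The next definition does not require $\alpha\in\cH$. This matters because a limit of forms in $\cH$ on varying spaces is not known in advance to lie in $\cH$.

\begin{dfn}
An admissible form $\alpha$ is \emph{flat at $o$} if, for all $t\in(0,1]$, $p\in(1,2]$ and trigonometric polynomials $F$ with $\inf F>0$,
\begin{equation}\label{eq:flat}
t\,(\cP_tF)^{p-2}|D\cP_tF|^2\le\frac{p-1+C_0t}{p(p-1)^2}\bigl(\cP_t(F^p)-(\cP_tF)^p\bigr)\quad\text{a.e.\ on }B_3(o)\times\R .
\end{equation}
\end{dfn}
By continuity in $z$, the inequality then holds for a.e.\ $x$ and all $z$.

\begin{thm}[Limits of almost closed forms]\label{thm:flat}
Let $(X_j,o_j)\to(X,o)$. Let $\alpha_j\in\cH(X_j)$ be admissible and supported in a fixed bounded set, with $\sup_j(\|\alpha_j\|_\infty+\|\delta\alpha_j\|_\infty)<\infty$. If $\alpha_j\to\alpha$ strongly and $\|d\alpha_j\|_{L^2(B_4(o_j))}\to0$, then $\alpha$ is admissible and flat at $o$.
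\end{thm}
\begin{proof}
Admissibility follows from (S5). Fix $F$, $p$ and $T\le1$, and let $A$ be the fraction in \eqref{eq:flat} at $t=T$. Extend the coefficients of $F$ to $\Lip_c$ functions on the ambient space. Then $F$ has a uniform positive lower bound on $X_j\times\R$ for large $j$. Let $\psi\ge0$ be a trigonometric polynomial of the same period on the ambient space, vanishing for $x$ outside a compact subset of $B_3(o)$.
\begin{itemize}
\item We first find an approximate subsolution on $X_j$, dropping $j$ from the notation. Put
\[
u=\cP_tF,\qquad\omega=Du,\qquad Q=u^{p-2}|\omega|^2,\qquad q=2-p .
\]
By Lemma~\ref{lem:FKI}, the coefficients of $u$ are bounded and Lipschitz, uniformly in $j$ and $t\le T$. By the spectral theorem they depend smoothly on $t>0$ in $\Dom(\Delta)$. So Proposition~\ref{prp:bochner} applies to $u$. It says that
\[
(\cL-\partial_t)|\omega|^2\ge2|\nabla^\alpha\omega|^2+2K|\omega|^2
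\]
weakly, up to an error which we leave aside until the next step. Put $H=\nabla^\alpha\omega-q\,\omega\otimes\omega/u$. The product and chain rules give
\begin{gather*}
(\cL-\partial_t)Q\ge R+2KQ,\qquad R:=u^{p-2}\bigl(2|H|^2+q(1-q)|\omega|^4/u^2\bigr),\\
DQ=u^{p-2}\bigl(2H(\cdot,\omega)+q|\omega|^2\omega/u\bigr).
\end{gather*}
Hence $|DQ|^2\le4QR/(p-1)$. With the cutoff $\varphi$ of (S1) at $o_j$,
\[
(\cL-\partial_t)(\varphi^2Q)\ge\varphi^2R-4\varphi|d\varphi||DQ|-\bigl(|\Delta\varphi^2|+2|K|\bigr)Q\ge-\frac{C_0}{p-1}Q .
\]
Also $(\cL-\partial_t)u^p=p(p-1)Q$. By the choice of $A$, the function $t\varphi^2Q+Au^p$ is a subsolution on $(0,T)$.

\item We test this inequality against $\psi_t=\cP_{T-t}\psi$. This uses Proposition~\ref{prp:bochner} exactly once, with $g=2t\varphi^2u^{p-2}\psi_t$. The function $g$ is supported over $B_4(o_j)$, and $g$, $Dg$, $u_z$, $\omega$, $\omega_z$ are uniformly bounded by Lemma~\ref{lem:FKI}. So $\mathrm{Err}(g)\to0$ as $j\to\infty$, uniformly in $t$. Integration over $(0,T)$ gives
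\[
\iint\psi\bigl(T(\cP_TF)^{p-2}|D\cP_TF|^2+A(\cP_TF)^p\bigr)\le A\iint F^p\,\cP_T\psi+o(1).
\]

\item We finally let $j\to\infty$. For each $\lambda$, the forms $\|ds+\ii\lambda\alpha_js\|_2^2$ converge in the sense of Mosco. Indeed, a weakly convergent sequence $s_j$ of bounded energy is bounded in $W^{1,2}$. It therefore converges strongly in $L^2_{\mathrm{loc}}$, and $\alpha_js_j$ converges strongly. Both Mosco inequalities now follow from (S5).

So the coefficients of $\cP_TF$ and $\cP_T\psi$ converge strongly, and also locally uniformly, being uniformly Lipschitz. The gradients $D\cP_TF$ converge weakly. The left side above is thus lower semicontinuous. The right side converges, because $F^p$ is constant for $x$ outside a bounded set and $\iint\cP_T\psi=\iint\psi$. Since $\psi$ is arbitrary, \eqref{eq:flat} holds on $X$.\qedhere
\end{itemize}
\end{proof}

\begin{cor}\label{cor:grad}
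Let $\alpha$ be flat at $o$. The following hold for a.e.\ $x\in B_3(o)$ and all $z$.
\begin{enumerate}
\item For $t\le1$ and every trigonometric polynomial $F$,
\begin{equation}\label{eq:RP}
2t\,|D\cP_tF|^2\le(1+C_0t)\,\cP_t(F^2).
\end{equation}
\item For $F\in\cS$ with $0<F\le1$,
\begin{equation}\label{eq:log}
|D\cP_1F|\le C\,\cP_1F\,\log(e/\cP_1F).
\end{equation}
Here $\cP_1F$ and all its $z$-derivatives have locally Lipschitz versions on $B_3(o)\times\R$.
\end{enumerate}
\end{cor}
\begin{proof}
For \eqref{eq:RP}, add a large constant to $F$ and take $p=2$.

If $F$ is a trigonometric polynomial with $0<\inf F$ and $F\le1$, then \eqref{eq:flat} gives $|D\cP_1F|^2\le C(p-1)^{-2}(\cP_1F)^{3-p}$. This holds a.e.\ for all rational $p$, hence for all $p$. The choice $p-1=1/\log(e/\cP_1F)$ yields \eqref{eq:log}.

For general $F$, cut off in $x$ and $z$, periodize, take Fej\'er means, and take a convex combination with $1$. This gives polynomials $F_k$ as above which converge pointwise to $F$ and have uniformly bounded $z$-derivatives. By \eqref{eq:log}, the functions $\cP_1F_k$ are locally uniformly Lipschitz on $B_3(o)\times\R$. Their gradients converge weakly, so \eqref{eq:log} holds a.e.\ for $F$. The same argument applies to affine functions of each $\partial_z^kF$. Thus $\cP_1F$ is, locally in $x$, a smooth function of $z$ with values in the Lipschitz functions. In particular, \eqref{eq:log} holds for all $z$.
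\end{proof}

\chapter{The Poincar\'e Lemma and the Hodge Theorem}
\section*{Overview}
We show that the holonomy of a flat form has an atom (Proposition~\ref{prp:atom}) and build a primitive from it (Theorem~\ref{thm:primitive}). The Poincar\'e lemma and the Hodge theorem follow in Section~\ref{sec:hodge}.

\section*{Prior work}
Gigli and Rigoni \cite{GR} showed that an $\RCD(0,N)$ space with $N$ independent harmonic one-forms is a flat torus. The topological counterpart is in \cite{MMP}. That a reverse Poincar\'e inequality bounds the Fisher information of a heat kernel is known; see for instance \cite{Bam}. Our use of the total mass in Theorem~\ref{thm:primitive} is analogous to Anderson's volume count on covering spaces \cite{And}.

\section{An atom of the holonomy}\label{sec:atom}
In this section $\alpha$ is flat at $o$, and $n=\dim X$. Define
\[
\sigma_t^\lambda(x,y)=\E_x[e^{\ii\lambda\sZ_t}\mid\sB_t=y],\qquad
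I_t(x)=\int|d_x\log p_t(x,y)|^2\,p_t(x,y)\,dm(y).
\]
Then $|\sigma_t^\lambda|\le1$, and $p_t\sigma_t^\lambda$ is the kernel of $P_t^\lambda$. For a ball $B$, the operator $P_t^\lambda\mathbf 1_B=P^\lambda_{t/2}P^\lambda_{t/2}\mathbf 1_B$ is Hilbert--Schmidt from $L^2$ to $W^{1,2}$. So the kernel may be differentiated in $x$ under the integral, and $\sigma_t^\lambda(\cdot,y)\in W^{1,2}_{\mathrm{loc}}$ for a.e.\ $y$. Below, $D_\lambda$ acts in $x$.

\begin{lem}\label{lem:fisher}
For $\lambda\ne0$, $t\le1$ and a.e.\ $x\in B_3(o)$,
\[
\int|D_\lambda\sigma_t^\lambda(x,y)|^2\,p_t(x,y)\,dm(y)\le\frac{n(1+C_0t)}{2t}-I_t(x).
\]
\end{lem}
\begin{proof}
Identify the cotangent fibers with $\R^n$. Consider $F=g+\operatorname{Re}(se^{\ii\lambda z})$, where the real function $g$ and the complex function $s$ range over countable $\mathbb Q$-subspaces of $\Lip_c$ that are dense in $C_c$. For a.e.\ $x$, \eqref{eq:RP} holds for all these $F$ at $z=0$. Applying the Riesz theorem to each of the $n$ components gives an $\R^n$-valued random variable $S$ with
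\[
D\cP_tF(x,0)=\E_x[S\,F(\sB_t,\sZ_t)],\qquad\E_x|S|^2\le\frac{n(1+C_0t)}{2t}.
\]
Varying $g$ and $s$, we find
\[
\E_x[S\mid\sB_t=y]=d_x\log p_t,\qquad
\E_x[Se^{\ii\lambda\sZ_t}\mid\sB_t=y]=D_\lambda\sigma_t^\lambda+\sigma_t^\lambda\,d_x\log p_t .
\]
Put $S'=S-\E_x[S\mid\sB_t]$. Then $D_\lambda\sigma_t^\lambda=\E_x[S'e^{\ii\lambda\sZ_t}\mid\sB_t=y]$ and $\E_x|S'|^2=\E_x|S|^2-I_t(x)$. Jensen's inequality finishes the proof.
\end{proof}

The bound does not depend on $\lambda$. We use this to control the bottom of the spectrum of all the operators $-\Delta_\lambda$ at once.

\begin{prp}\label{prp:ground}
There are $\eta,A>0$ and $r_1\in(0,\frac12]$, depending only on $K$ and $N$, with the following property. Let $x_0\in B_1(o)$ be $(\eta,r_0)$-regular, with $r_0\le r_1$. Then, for all $\lambda\ne0$ and $r\le r_0$,
\[
e_\lambda(r):=r^2\inf\bigl\{\|D_\lambda s\|_2^2:\ \|s\|_2=1,\ s=0\text{ outside }B_r(x_0)\bigr\}\le A .
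\]
\end{prp}
\begin{proof}
Write $B_r=B_r(x_0)$ and $\sigma=\sigma^\lambda_{r^2}$, and set
\[
a(r)=\fint_{B_r}\fint_{B_r}|\sigma|^2\,dm(y)\,dm(x),\qquad
b(r)=r^2\fint_{B_{2r}}\fint_{B_r}|D_\lambda\sigma|^2\,dm(y)\,dm(x).
\]
\begin{itemize}
\item We first show that $b(r)$ is as small as we wish, for all $r\le r_0$ and all $\lambda$, once $\eta$ and $r_1$ are small. Suppose that spaces $X_j$ converge to $\R^n$. We have $|d_x\log p_1|^2p_1=4|d_x\sqrt{p_1}|^2$. Convergence of heat kernels, lower semicontinuity of the energy in $x$, and Fatou's lemma in $y$ give
\[
\liminf_j\fint_{B_2}I_1\ge n/2 ,
\]
which is the Euclidean value. By scaling, $r^2\fint_{B_{2r}}I_{r^2}\ge n/2-\epsilon(\eta)$, where $\epsilon(\eta)\to0$ as $\eta\to0$ at a rate depending only on $K,N$. Lemma~\ref{lem:fisher} and the lower heat kernel bound give $b(r)\le C(\epsilon(\eta)+r_1^2)$.

\item We next bound $a(r)$ from below. For $\|s\|_2=1$, the spectral theorem and Jensen's inequality give $\<s,P_t^\lambda s\>\ge\exp(-t\|D_\lambda s\|_2^2)$. Therefore
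\begin{equation}\label{eq:HS}
\int_{B_r}\int_{B_r}|\sigma_t^\lambda|^2p_t^2\ge\|\mathbf 1_{B_r}P_t^\lambda\mathbf 1_{B_r}\|_{\mathrm{op}}^2\ge\exp\bigl(-2t\,e_\lambda(r)/r^2\bigr).
\end{equation}
With $t=r^2$ and the upper heat kernel bound, this gives $a(r)\ge c\,e^{-2e_\lambda(r)}$.

\item We now pass to the next scale. Let $\chi\colon X\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $B_r$ and to $0$ outside $B_{2r}$. Use $\chi\sigma(\cdot,y)$ as a trial function. Since $|d|\sigma||\le|D_\lambda\sigma|$, the Poincar\'e inequality gives
\[
e_\lambda(2r)\int_{B_r}|\sigma|^2\le8\int_{B_{2r}}\bigl(|\sigma|^2+r^2|D_\lambda\sigma|^2\bigr)\le C\int_{B_r}|\sigma|^2+Cr^2\int_{B_{2r}}|D_\lambda\sigma|^2 .
\]
Averaging over $y\in B_r$, we obtain $e_\lambda(2r)\le C_1(1+b(r)/a(r))$, with $C_1=C_1(K,N)$.
\end{itemize}
A plain cutoff function shows that $e_\lambda(r)\le C_2(K,N)$ when $r|\lambda|\|\alpha\|_\infty\le1$. Put $A=\max\{2C_1,C_2\}$, and choose $\eta,r_1$ so that $b(r)\le c\,e^{-2A}$. Then $e_\lambda(r)\le A$ implies $b(r)\le a(r)$, and so $e_\lambda(2r)\le A$. For each $\lambda$, induction upward from a small scale proves the claim.
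\end{proof}

We keep this $\eta$ from now on, and always decrease $r_0$ so that $r_0\le r_1$.

\begin{prp}\label{prp:atom}
Let $B_1(o)$ contain an $(\eta,r_0)$-regular point. There is $c_0=c_0(K,N,r_0)>0$ such that, for every $\varepsilon>0$, some $h\in\Lip_c$ satisfies
\[
\mathbb P_x\bigl(|\sZ_1-h(\sB_1)|\le\varepsilon\bigr)\ge c_0
\]
for all $x$ in a subset of $B_2(o)$ of positive measure.
\end{prp}
\begin{proof}
Let $B=B_{r_0}(x_0)$, where $x_0$ is the regular point. Take $t=1$ in \eqref{eq:HS} and use $p_1\le C/m(B)$ on $B\times B$. We obtain $c_0$ such that
\[
\fint_B\E_x|\sigma_1^\lambda(x,\sB_1)|^2\,dm(x)\ge2c_0\qquad\text{for every }\lambda\ne0 .
\]
The function $\lambda\mapsto\sigma_1^\lambda(x,y)$ is the Fourier transform of the law $\nu_{x,y}$ of $\sZ_1$ given $\sB_0=x$ and $\sB_1=y$. By Wiener's lemma,
\[
\lim_{L\to\infty}\frac1{2L}\int_{-L}^L|\sigma_1^\lambda(x,y)|^2\,d\lambda=\sum_{a\in\R}\nu_{x,y}(\{a\})^2\le\max_{a\in\R}\nu_{x,y}(\{a\}).
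\]
Let $h_x(y)$ be the leftmost atom of maximal mass, or $0$ if there is no atom. Dominated convergence gives $\mathbb P_x(\sZ_1=h_x(\sB_1))\ge2c_0$ for $x$ in a set of positive measure. Approximate each $h_x$ in probability by a member of a fixed countable dense subset of $\Lip_c$. By countability, one member works for a set of $x$ of positive measure.
\end{proof}

\section{From an atom to a primitive}
\begin{thm}[Flat forms are exact]\label{thm:primitive}
Let $\alpha$ be flat at $o$, and let $B_1(o)$ contain an $(\eta,r_0)$-regular point. There are $\rho=\rho(K,N,r_0)\in(0,\frac12)$ and $f\in\Lip_c$ such that $\alpha=df$ on $B_{2\rho}(o)$.
\end{thm}
By (S2), the second hypothesis always holds for some $r_0$. The point $o$ may be singular.
\begin{proof}
Fix $\varepsilon>0$ and take $h$ from Proposition~\ref{prp:atom}. Let $\Theta(z)=1/(1+e^{-z})$, so that $0<\Theta'\le1$ and $|\Theta''|\le\Theta'$. Define
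\[
U=\cP_1\Bigl[\Theta\Bigl(\frac{z-h(x)}\varepsilon\Bigr)\Bigr],\qquad
G=\varepsilon U_z=\cP_1\Bigl[\Theta'\Bigl(\frac{z-h(x)}\varepsilon\Bigr)\Bigr].
\]
We use the versions on $B_3(o)\times\R$ given by Corollary~\ref{cor:grad}. Since $h$ and $\E_x\sZ_1^2$ are bounded, $U(x,\cdot)$ increases from $0$ to $1$ for every $x$. So $G\,dz/\varepsilon$ is a probability measure on $\R$. Moreover,
\begin{equation}\label{eq:UG}
\varepsilon|G_z|\le G,\qquad|DU|\le C,\qquad|DG|\le CG\log(e/G)\le C .
\end{equation}
The first inequality shows that $G>0$ everywhere.
\begin{itemize}
\item We first carry the atom to $o$. Put $J(x)=\int G^2\,dz/\varepsilon\in(0,1]$. Since $\int GG_z\,dz=0$, we have $dJ=2\int G\,DG\,dz/\varepsilon$. The function $u\log(e/u)$ is concave. So \eqref{eq:UG} and Jensen's inequality for $G\,dz/\varepsilon$ give
\[
|dJ|\le CJ\log(e/J).
\]
Thus $\log\log(e/J)$ is locally $C$-Lipschitz on $B_3(o)$. From $G(x,z)\ge G(x,0)e^{-|z|/\varepsilon}$ we get $J(x)\ge G(x,0)^2$. By the choice of $h$, $G(x,0)\ge\Theta'(1)c_0$ at some $x\in B_2(o)$. Hence $J(o)\ge c_1$, where $c_1=c_1(K,N,r_0)>0$ does not depend on $\varepsilon$. As $J(o)$ is an average of $G(o,\cdot)$, there is $z_0$ with $G(o,z_0)\ge c_1$.

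\item We next follow the quantile through $(o,z_0)$. Define $q$ on $B_3(o)$ by $U(x,q(x))=U(o,z_0)$. Since $U_z$ is positive and continuous, $q$ is locally Lipschitz. The chain rule applies to $U(x,q(x))$ and to $g(x):=G(x,q(x))$, because $U$ and $G$ are locally smooth in $z$ with values in the Lipschitz functions. At $(x,q(x))$ it gives
\[
0=DU+\frac G\varepsilon(dq-\alpha),\qquad
dg=DG+G_z(dq-\alpha)=DG-\frac{\varepsilon G_z}G\,DU .
\]
By \eqref{eq:UG}, $|dg|\le C$. So $g\ge c_1/2$ on $B_{4\rho}(o)$ for some $\rho=\rho(K,N,r_0)$. On that ball,
\[
|dq-\alpha|\le2C\varepsilon/c_1 .
\]
\end{itemize}
Now let $\varepsilon\to0$. The functions $q-q(o)$ are uniformly Lipschitz on $B_{2\rho}(o)$, and a subsequential limit has differential $\alpha$. Extend it to an element of $\Lip_c$.
\end{proof}

\section{The Hodge theorem}\label{sec:hodge}
We say that $\beta$ is \emph{coclosed in} an open set if $\int\<\beta,dg\>\,dm=0$ for all $g\in W^{1,2}$ with compact support in that set.

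\begin{lem}\label{lem:gauge}\;
\begin{enumerate}
\item $\cH_d\cap\Dom(\delta)=\cH$.
\item Let $\beta\in\cH_d$ be coclosed in $B_{12}(o)$, and suppose that
\begin{equation}\label{eq:M}
\Bigl|\int\<d\beta,d\theta\>\,dm\Bigr|\le M\|\theta\|_1\quad\text{for all }\theta\in\cH\text{ with compact support in }B_{12}(o).
\end{equation}
Let $\chi=\min\{1,(5-\mathsf d(o,\cdot))_+\}$. Then $\chi\beta\in\cH$ is admissible, and
\[
\|\chi\beta\|_\infty+\|\delta(\chi\beta)\|_\infty\le C\Bigl(M+\Bigl(\fint_{B_{12}(o)}|\beta|^2\Bigr)^{1/2}\Bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\omega\in\cH_d\cap\Dom(\delta)$, and let test forms $\omega_k$ converge to it in $\cH_d$. Put $g_k=(1-\Delta)^{-1}\delta(\omega_k-\omega)$. Then $\|g_k\|_{W^{1,2}}\le\|\omega_k-\omega\|_2$ and $\delta(\omega_k-dg_k-\omega)=g_k$. So the forms $\omega_k-dg_k\in\cH$ converge to $\omega$ in the norm of $\cH$. This proves~1.

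By~1, the product of $\beta$ with any Lipschitz function of compact support in $B_{12}(o)$ lies in $\cH$. Apply \eqref{eq:K} to such a product which equals $\beta$ on $B_{11}(o)$. By \eqref{eq:M},
\[
\int\<d|\beta|,df\>\,dm\le\int f\,(M+|K||\beta|)\,dm
\]
for $f=\zeta^2(|\beta|-k)_+$, where $k\ge0$ and $\zeta\colon X\to[0,1]$ is Lipschitz and supported in $B_{10}(o)$. These are the test functions of De Giorgi's iteration. With the Sobolev inequality of (S1), the iteration gives the stated bound for $|\beta|$ on $B_5(o)$. Finally, $\delta(\chi\beta)=-\<d\chi,\beta\>$.
\end{proof}

\begin{thm}[Poincar\'e lemma]\label{thm:poincare}
Let $X$ be an $\RCD(K,N)$ space, and let $\alpha\in\cH_d$ satisfy $d\alpha=0$ a.e.\ on an open set $V$. Then each point of $V$ has a neighborhood on which $\alpha=df$ for some $f\in W^{1,2}(X)$.
\end{thm}
\begin{proof}
Let $o\in V$. After rescaling, $B=B_{12}(o)\subset V$ and $m(X\setminus B)>0$. Let $g$ minimize $\|\alpha-dg\|_2$ in $W_0^{1,2}(B)$. Then $\beta=\alpha-dg$ satisfies the hypotheses of Lemma~\ref{lem:gauge} with $M=0$. Theorem~\ref{thm:flat}, applied to a constant sequence, shows that $\chi\beta$ is flat at $o$. By Theorem~\ref{thm:primitive}, it is exact near $o$.
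\end{proof}

If $\alpha=df_k$ on the members of an open cover, the locally constant functions $f_k-f_l$ form a \v Cech cocycle. Its class $[\alpha]\in H^1(X;\R)$ vanishes exactly when $\alpha$ is globally exact. On a compact space, an exact coclosed form is zero. Therefore
\begin{equation}\label{eq:inj}
\text{for compact $X$, the map $\alpha\mapsto[\alpha]$ is injective on locally exact coclosed forms.}
\end{equation}

\begin{thm}[Hodge theorem]\label{thm:hodge}
For every compact $\RCD(K,N)$ space, $\alpha\mapsto[\alpha]$ is an isomorphism from $\ker\Delta_H$ onto $H^1(X;\R)$. In particular, $\dim H^1_{\mathrm{dR}}(X)=b_1(X)$.
\end{thm}
\begin{proof}
The map is defined by Theorem~\ref{thm:poincare} and injective by \eqref{eq:inj}. Let $(c_{kl})$ be a cocycle on a finite open cover $(V_k)$, and let $(\phi_k)$ be a subordinate Lipschitz partition of unity. The functions $f_k=\sum_lc_{kl}\phi_l$ on $V_k$ satisfy $f_k-f_l=c_{kl}$. So the forms $df_k$ glue to $\alpha=\sum_k\phi_k\,df_k\in\cH_d$, and $d\alpha=\sum_kd\phi_k\wedge\alpha=0$. Subtract from $\alpha$ its projection onto the closed subspace $dW^{1,2}$. The result has the same class and is closed and coclosed. It lies in $\cH$ by Lemma~\ref{lem:gauge}, so it is harmonic.
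\end{proof}

\chapter{Convergence of the Heat Flow on One-Forms}\label{ch:conv}
\section*{Overview}
When the dimension does not drop, bounded forms of bounded energy converge strongly. Together with the previous chapters, this rules out small eigenvalues (Theorem~\ref{thm:gap}). For the whole spectrum, the difficulty is to show that a limit of eigenforms belongs to $\cH$. We do so by applying the Poincar\'e lemma at every scale (Proposition~\ref{prp:decay}).

\section*{Prior work}
For manifolds, strong compactness of one-forms is due to Honda \cite{Hon18}. The link between spectral convergence, Betti numbers and a uniform gap is taken from \cite{Hon17,HM}. The stability of $b_1$ in Theorem~\ref{thm:gap} is known \cite{SRZ}. The iteration in Proposition~\ref{prp:decay} is Campanato's.

\section{Absence of small eigenvalues}
\begin{lem}\label{lem:compact}
Let $(X_j,o_j)\to(X,o)$, with $\dim X_j=\dim X=n$. Let $\alpha_j\in\cH(X_j)$ be supported in a fixed bounded set, with $\sup_j(\|\alpha_j\|_\infty+\EH(\alpha_j))<\infty$. Then a subsequence converges strongly.
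\end{lem}
\begin{proof}
Pass to a weak limit $\alpha$. By (S3), the functions $|\alpha_j|^2$ and $\<\alpha_j,du_j\>$ are bounded in $W^{1,2}$ for each test sequence $u_j\to u$. Along a subsequence they converge strongly, to $|\alpha|^2+w$ for some function $w$ and to $\<\alpha,du\>$, respectively. Take $n$ test sequences. The Gram determinant of $\alpha_j,du_j^1,\dots,du_j^n$ vanishes, and so does that of $\alpha,du^1,\dots,du^n$. Subtracting the second from the limit of the first, we get
\[
w\,\det(\<du^k,du^l\>)_{k,l\le n}=0 .
\]
Countably many such differentials $du$ generate the cotangent module of $X$. So $w=0$, and the norms converge.
\end{proof}

Let $\lambda_+(X)$ be the smallest positive eigenvalue of $\Delta_H$. By Theorem~\ref{thm:hodge}, $\lambda_+(X)=\mu_{b_1(X)+1}(X)$.

\begin{thm}[Uniform gap]\label{thm:gap}
Let $X_j\to X$ be $\RCD(K,N)$ spaces of bounded diameter, with $\dim X_j=\dim X$. Then $\liminf_j\lambda_+(X_j)>0$,  and $b_1(X_j)=b_1(X)$ for large $j$.
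\end{thm}
\begin{proof}
Put $l=b_1(X)+1$, and suppose that $\mu_l(X_j)\to0$ along a subsequence. By (S4) and Lemma~\ref{lem:compact}, the first $l$ eigenforms subconverge strongly to $l$ orthonormal coclosed forms on $X$. These are flat at every point by Theorem~\ref{thm:flat}, hence locally exact by Theorem~\ref{thm:primitive}. This contradicts \eqref{eq:inj}.

So $\liminf_j\mu_l(X_j)>0$, and Theorem~\ref{thm:hodge} gives $b_1(X_j)\le b_1(X)$ for large $j$. The reverse inequality follows from (S7). Hence $\lambda_+(X_j)=\mu_l(X_j)$ for large $j$.
\end{proof}

\section{Spectral convergence}
From now on all spaces are noncollapsed $\RCD(K,n)$ spaces. For a one-form $\alpha$, put
\[
E_\alpha(x,r)=\inf_{f\in W^{1,2}(X)}\Bigl(\fint_{B_r(x)}|\alpha-df|^2\Bigr)^{1/2}.
\]

\begin{lem}\label{lem:step}
There is $\rho=\rho(K,n,v)\in(0,\frac12)$ with the following property. For each $\varepsilon>0$ there is $C_\varepsilon=C_\varepsilon(K,n,v)$ such that, if $m(B_1(o))\ge v$ and $\beta,M$ are as in Lemma~\ref{lem:gauge}, then
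\[
E_\beta(o,\rho)\le\varepsilon\Bigl(M+\Bigl(\fint_{B_{12}(o)}|\beta|^2\Bigr)^{1/2}\Bigr)+C_\varepsilon\Bigl(\fint_{B_{12}(o)}|d\beta|^2\Bigr)^{1/2}.
\]
\end{lem}
\begin{proof}\;
\begin{itemize}
\item We first show that $B_1(o)$ contains an $(\eta,r_0)$-regular point, with $r_0=r_0(K,n,v)$. By compactness, it suffices to find one $r_0$ for the tail of each convergent sequence of spaces. In the unit ball of the limit, choose a small ball of almost Euclidean volume around a regular point. Its approximating balls have almost Euclidean volume by (S6). By the Bishop--Gromov inequality, so do all smaller concentric balls. By (S6) again, their centers are $(\eta,r_0)$-regular with a common $r_0$. Let $\rho$ be the radius that Theorem~\ref{thm:primitive} assigns to $r_0(K,n,v)$.

\item Suppose now that the estimate fails for some $\varepsilon$. Then there are forms $\beta_j$ on a convergent sequence of spaces for which the bracket multiplying $\varepsilon$ equals $1$, $E_{\beta_j}(o_j,\rho)\ge\varepsilon$, and $\|d\beta_j\|_{L^2(B_{12}(o_j))}\to0$. By Lemmas~\ref{lem:gauge} and~\ref{lem:compact}, the cutoffs $\chi_j\beta_j$ subconverge strongly. By Theorems~\ref{thm:flat} and~\ref{thm:primitive}, the limit equals some $df$ on $B_{2\rho}(o)$. Choose $f_j$ with $df_j\to df$ strongly. Then $\|\beta_j-df_j\|_{L^2(B_\rho(o_j))}\to0$, a contradiction.\qedhere
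\end{itemize}
\end{proof}

\begin{prp}\label{prp:decay}
Suppose that $\operatorname{diam}X\le D$ and $m(X)\ge v$. Let $\alpha$ be a coclosed eigenform with $\|\alpha\|_2=1$ and eigenvalue at most $\Lambda$. Then
\[
\|E_\alpha(\cdot,r)\|_{L^2(X)}\le Cr\qquad\text{for all }r\le1,\qquad C=C(K,n,D,v,\Lambda).
\]
\end{prp}
\begin{proof}
Here constants may depend on $K,n,D,v,\Lambda$. By Bishop--Gromov, $cr^n\le m(B_r(x))\le Cr^n$ for $r\le1$. Choose $r_*\le1$ so that every ball of radius $r_*$ has measure less than $v/2$.

Let $r\le r_*$, and let $f$ be a competitor for $E_\alpha(x,r)$. By minimizing over $f+W_0^{1,2}(B_r(x))$, we may assume that $\beta=\alpha-df$ is coclosed in $B_r(x)$. We have $d\beta=d\alpha$ and $E_\beta=E_\alpha$. The eigenvalue equation and (S4) give $|\int\<d\beta,d\theta\>\,dm|\le C\|\theta\|_1$ for all $\theta\in\cH$.

Apply Lemma~\ref{lem:step} after multiplying the distance by $12/r$, and put $\kappa=\rho/12$. Since $\rho$ does not depend on $\varepsilon$, we may take $\varepsilon=\kappa/2$. Scaling back and taking the infimum over $f$, we obtain
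\[
E_\alpha(x,\kappa r)\le\frac\kappa2E_\alpha(x,r)+Cr^2+Cr\Bigl(\fint_{B_r(x)}|d\alpha|^2\Bigr)^{1/2}.
\]
Now take $L^2$ norms in $x$, using Fubini's theorem for the last term. The function $y(r)=\|E_\alpha(\cdot,r)\|_2/r$ satisfies $y(\kappa r)\le\frac12y(r)+C$. It is bounded on $[\kappa r_*,1]$, and hence on $(0,1]$.
\end{proof}

\begin{thm}[Spectral convergence]\label{thm:spectral}
Let $X_j$ be noncollapsed $\RCD(K,n)$ spaces with $\operatorname{diam}X_j\le D$ and $m(X_j)\ge v>0$, converging to $X$ in the Gromov--Hausdorff sense.
\begin{enumerate}
\item For every $k$, $\mu_k(X_j)\to\mu_k(X)$.
\item Orthonormal bases of eigenforms subconverge strongly to an orthonormal basis of eigenforms on $X$.
\item If $\omega_j\to\omega$ strongly, then $e^{-t\Delta_H}\omega_j\to e^{-t\Delta_H}\omega$ strongly for every $t>0$.
\end{enumerate}
\end{thm}
\begin{proof}
By (S6), $X$ is noncollapsed and the measures converge.
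\begin{itemize}
\item We first prove the upper bound. Let $\theta_j$ be a finite sum of forms $g_j\,du_j$ made from test sequences. By (S5), $\theta_j\to\theta$ strongly and $\EH(\theta_j)\to\EH(\theta)$. These limits $\theta$ are dense in $\cH(X)$. Indeed, for a test function $f$, $P_tf\to f$ in $\Dom(\Delta)$ with bounded Lipschitz constants. The min--max principle gives $\limsup_j\mu_k(X_j)\le\mu_k(X)$.

\item We next show that limits of eigenforms lie in $\cH(X)$. The decomposition $\cH=d\Dom(\Delta)\oplus(\cH\cap\ker\delta)$ is orthogonal both in $L^2$ and for $\EH$. So we may treat exact and coclosed eigenforms separately. Let $\alpha_j$ be normalized eigenforms with bounded eigenvalues. By (S4) and Lemma~\ref{lem:compact}, we may assume that $\alpha_j\to\alpha$ strongly. Then $\alpha\in\Dom(\delta)$ and $\delta\alpha_j\to\delta\alpha$ weakly. By Lemma~\ref{lem:gauge}, it is enough to show that $\alpha\in\cH_d$. If the $\alpha_j$ are exact, then so is $\alpha$, and we are done.

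Suppose that they are coclosed. Fix a small $r$ and a maximal $r$-separated set $\{x_l\}$ in $X$, and choose $x_{l,j}\to x_l$. For $x\in B_r(x_{l,j})$ we have $E_{\alpha_j}(x_{l,j},3r)\le CE_{\alpha_j}(x,4r)$. For large $j$, Proposition~\ref{prp:decay} and bounded overlap give functions $f_{l,j}$ with
\[
\sum_l\int_{B_{3r}(x_{l,j})}|\alpha_j-df_{l,j}|^2\le Cr^2 ,
\]
where $C$ is independent of $j$ and $r$. Subtract the averages of the $f_{l,j}$, cut them off, and pass to the limit by (S5). We obtain $f_l\in W^{1,2}(X)$ with $\sum_l\int_{B_{2r}(x_l)}|\alpha-df_l|^2\le Cr^2$.

Let $(\phi_l)$ be a partition of unity subordinate to the balls $B_{2r}(x_l)$, with $|d\phi_l|\le C/r$. The form $\alpha^r=\sum_l\phi_l\,df_l\in\cH_d$ satisfies
\[
\alpha^r-\alpha=\sum_l\phi_l\,(df_l-\alpha),\qquad d\alpha^r=\sum_ld\phi_l\wedge(df_l-\alpha).
\]
So $\|\alpha^r-\alpha\|_2\le Cr$ and $\|d\alpha^r\|_2\le C$. Letting $r\to0$, weak compactness in $\cH_d$ gives $\alpha\in\cH_d$.

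\item We then prove lower semicontinuity. Let $\alpha_j\to\alpha$ be a fixed finite linear combination of sequences as above. Let $\Phi_j\to\Phi$ be a finite sum of two-forms $g_j\,du_j\wedge du_j'$ made from test sequences. The form $\delta\Phi_j$ involves only bounded first derivatives, Laplacians and Hessians, so it is bounded in $L^2$ by \eqref{eq:W}. For $\theta_j$ as in the first step,
\[
\int\<\delta\Phi_j,\theta_j\>=\int\<\Phi_j,d\theta_j\>\longrightarrow\int\<\Phi,d\theta\>=\int\<\delta\Phi,\theta\> .
\]
Hence $\delta\Phi_j\to\delta\Phi$ weakly, and
\[
\int\<d\alpha_j,\Phi_j\>=\int\<\alpha_j,\delta\Phi_j\>\longrightarrow\int\<\alpha,\delta\Phi\>=\int\<d\alpha,\Phi\> .
\]
The forms $\Phi$ are dense in $L^2(\Lambda^2T^*X)$, and $\|\Phi_j\|_2\to\|\Phi\|_2$. Together with the weak convergence of $\delta\alpha_j$, this gives $\EH(\alpha)\le\liminf_j\EH(\alpha_j)$.
\end{itemize}
Given any subsequence, pass to a further one along which $\mu_k(X_j)\to\mu_k^*$ and the $k$-th eigenform converges strongly to some $\alpha^k$, for every $k$. The forms $\alpha^k\in\cH(X)$ are orthonormal, and
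\[
\EH\Bigl(\sum_ka_k\alpha^k\Bigr)\le\sum_k\mu_k^*a_k^2
\]
for all finite sums. By min--max, $\mu_k(X)\le\mu_k^*$. With the first step, this proves~1. By induction on $k$, the form $\alpha^k$ minimizes the Rayleigh quotient on the orthogonal complement of its predecessors, which proves~2. Statement~3 follows by expanding in eigenforms, since the terms after the $k$-th have total norm at most $e^{-t\mu_k(X_j)}\|\omega_j\|_2$.
\end{proof}

\begin{rem}
Let $\mathsf Q_t$ be the damped transport, namely $e^{-Kt}$ times the transport that \cite{Mis} associates with the Kato form in (S4). For $t_1<\dots<t_l<t$,
\[
\E_x\Bigl[\prod_kf_k(\sB_{t_k})\;\mathsf Q_t^*\omega(\sB_t)\Bigr]
=e^{-t_1\Delta_H}f_1\,e^{-(t_2-t_1)\Delta_H}\cdots f_l\,e^{-(t-t_l)\Delta_H}\omega\,(x).
\]
So, by Theorem~\ref{thm:spectral}, the damped transports converge when tested against continuous cylinder functions.
\end{rem}

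\section{On Riemannian manifolds}
On a closed manifold, $\cH$ is the usual Sobolev space and $\Delta_H$ is the usual Hodge Laplacian.

\begin{cor}\label{cor:gap}
There is $c=c(n,K,D,v)>0$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold with $\operatorname{Ric}\ge K$, $\operatorname{diam}M\le D$ and $\operatorname{vol}M\ge v$. Then every one-form $\omega$ orthogonal to the harmonic forms satisfies
\[
\int_M\bigl(|d\omega|^2+|\delta\omega|^2\bigr)\,d\mathrm{vol}\ge c\int_M|\omega|^2\,d\mathrm{vol}.
\]
The same holds for noncollapsed $\RCD(K,n)$ spaces with these bounds.
\end{cor}
\begin{proof}
Otherwise there is a sequence with $\lambda_+\to0$. By (S6), it subconverges to a space of dimension $n$. This contradicts Theorem~\ref{thm:gap}.
\end{proof}

\begin{ex}
The volume bound is needed. Shrink the Hopf fibers of $S^3$. The resulting Berger spheres have positive Ricci curvature and converge to a round $S^2$. The unit vertical form is coclosed, and its exterior derivative tends to zero. So $\lambda_+=\mu_1\to0$ \cite{CoC}, although $\mu_1(S^2)>0$. Thus both Theorem~\ref{thm:gap} and Theorem~\ref{thm:spectral} can fail when the dimension drops.
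\end{ex}

\renewcommand{\bibname}{References}
\end{document}
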